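\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\texttt{Step~#1.}}

\begin{document}

\title[Onsager's exponent and the free surface]{Onsager's exponent is the threshold of interior regularity for the free-boundary Euler equations}
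\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Euler equations in two and three dimensions with a free surface and no surface tension, and we determine how regular the flow must be away from the surface for the surface to keep its regularity. Under the Rayleigh-Taylor condition, the $H^m$ norm of the solution in an arbitrarily thin neighborhood of the surface, $m\ge4$, obeys an a~priori bound in which the rest of the flow enters only through its energy and its norm in $L^1_tL^\infty_x\cap L^3_tW^{1/3,3}_x$. The exponent $1/3$ is optimal. For every $s<1/3$ there are smooth flows, irrotational near the surface and arbitrarily small in $L^\infty_tW^{s,3}_x$, whose surface undergoes norm inflation while the Rayleigh-Taylor coefficient stays almost constant. The cause is a parametric resonance with a small submerged vortex. We also construct planar flows from data that are only $W^{1,p}$, $p>2$, away from the surface.
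\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Euler equations
\[
 \p_tu+u\cdot\na u+\na p=-ge_d,\qquad \div u=0
\]
in a moving domain of dimension $d\in\{2,3\}$, whose upper boundary is free and carries no surface tension. We ask how much regularity the flow needs \emph{away} from the free boundary in order for the boundary to remain regular.

Local well-posedness in Sobolev spaces is due to Wu \cite{W1,W2} for irrotational flows. With vorticity it was developed in \cite{ChL,Lin,CS,SZ,ZZ} under the Rayleigh-Taylor sign condition, without which the problem can be ill-posed \cite{E}. Wang, Zhang, Zhao, and Zheng \cite{WZZZ} reached $H^s$ with $s>d/2+1$, which is the limit for the Euler equations even without a boundary \cite{BL}. Ifrim, Pineau, Tataru, and Taylor \cite{IPTT} proved Hadamard well-posedness in this range, together with a continuation criterion in which the velocity is measured in $L^1_tW^{1,\infty}_x$.

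Kukavica and O\.za\'nski \cite{KO} and Aydin, Kukavica, O\.za\'nski, and Tuffaha \cite{AKOT} separated the roles of the boundary and of the interior. In \cite{AKOT}, which is our starting point, a three-dimensional Lagrangian flow is constructed from $u_0\in H^{2.5+\delta}$, and the additional regularity of the vorticity demanded by the free boundary is assumed only in an arbitrarily small neighborhood of that boundary.

In all these results on rotational flows the velocity is Lipschitz throughout the fluid. They do not tell whether the surface needs this. Since the interior acts on the surface only through the pressure, and the far field of the pressure is smooth, one might even guess that finite energy is enough. We show that the answer lies in between. The surface needs one third of a derivative in $L^3$, and no fewer. This is the exponent of Onsager's conjecture on energy conservation \cite{O,CET}.

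The reason is that the far field is smooth in space but need not be smooth in time. Surface waves solve a wave-type equation whose leading coefficient is the Rayleigh-Taylor coefficient $a$, and such equations are sensitive to the time regularity of their coefficients, as is known from Colombini, De~Giorgi, and Spagnolo \cite{CDS}. In \cite{IPTT} the material derivative of $a$ is controlled by the Lipschitz norm of the velocity, up to a logarithm. We find that the contribution of the interior is bounded by $\|u\|_{W^{1/3,3}}^3$. Below this regularity the interior can shake the surface quickly enough to excite the Faraday instability \cite{BU}, with no external force. The sign of $a$ plays no part in this, in contrast with Su's result \cite{Su} that submerged point vortices can destroy the sign condition.

\subsection{The Euler equations in a periodic slab}

Let $\T=\R/2\pi\mathbb Z$, $g\ge0$, and
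\[
 \Omega(t)=\{(x',x_d)\in\T^{d-1}\times\R:\ 0<x_d<h(t,x')\},
\]
with the bottom $\Gamma_0$ and the free surface $\Gamma_1(t)$. Set $P=p+gx_d$, $N=(-\na h,1)$, and $D_t=\p_t+u\cdot\na$. The problem reads
\begin{equation}\label{euler}
\begin{aligned}
 &D_tu+\na P=0,\quad \div u=0&&\text{in }\Omega(t),\\
 &P=gh,\quad \p_th=u\cdot N&&\text{on }\Gamma_1(t),\\
 &u_d=0&&\text{on }\Gamma_0 .
\end{aligned}
\end{equation}
Smooth solutions conserve $\|u\|_{L^2}^2+g\|h\|_{L^2}^2$. We write $\omega=\curl u$ and regard traces on $\Gamma_1(t)$ as functions of $x'$. The Rayleigh-Taylor coefficient is
\[
 a=-\p_dp|_{\Gamma_1}=g-\p_dP|_{\Gamma_1}.
\]

To describe neighborhoods of the surface, fix $\rho>0$ and $\beta\in C^\infty(\T^{d-1})$ with $\beta\ge10\rho$, and let $r(x)=\beta(x')-|x_d|$. Define the collars and the layers
\[
 \cC_j(t)=\{x\in\Omega(t):r<j\rho\},\qquad \cL_{i,j}=\{x_d>0,\ i\rho<r<j\rho\}.
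\]
The surface will stay in $\{|r|\le\rho\}$. Any positive continuous initial height and any small $\rho$ can be accommodated by a choice of $\beta$. Fix an integer $m\ge4$ and put
\[
 \cN(t)=\|h(t)\|_{H^m}+\|u(t)\|_{H^m(\cC_8(t))}.
\]

We extend the flow to $\{|x_d|<h\}$ by reflection, with $u_d$ odd and with $P$ and the other components even. The extension is Lipschitz and solves the Euler equations. The symbol $\|u\|_{W^{s,3}}$ always denotes the Sobolev-Slobodeckij norm of this extension. For $s=1/3$ and Lipschitz $h$, it is dominated by the norm of $C^\alpha(\Omega)$ with $\alpha>1/3$, and by the norm of $H^{5/6}(\Omega)$.

\subsection{The main results}

\begin{thm}[One third of a derivative suffices]\label{T1}
Let $d\in\{2,3\}$ and $K,b>0$. There exist $\varepsilon,M>0$, depending only on $K,b,m,g,\beta,\rho$, with the following property. Let $(u,h)$ be a smooth solution of \eqref{euler} on $[0,T]$ such that
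\[
 |h_0-\beta|\le\rho/2,\qquad a(0)\ge b,\qquad \|h_0\|_{H^m}+\|u_0\|_{H^m(\cC_9(0))}+\|u_0\|_{L^2(\Omega(0))}\le K,
\]
and
\begin{equation}\label{ons}
 \int_0^T\bigl(1+\|u\|_{W^{1/3,3}}^3\bigr)\,dt\le\varepsilon .
\end{equation}
Assume also that one of the following holds:
\begin{enumerate}
\item[(a)] $\int_0^T\|u\|_{L^\infty(\Omega(t))}\,dt\le\varepsilon$;
\item[(b)] $\omega=0$ in $\cL_{2,9}\cap\Omega(t)$ for $t\in[0,T]$.
\end{enumerate}
Then $\cN\le M$, $a\ge b/2$, and $|h-\beta|\le\rho$ on $[0,T]$.
\end{thm}

Conditions (a) and (b) only prevent the rough part of the flow from being carried to the surface. Condition \eqref{ons} governs its action at a distance. The next theorem shows that, under either (a) or (b), the exponent in \eqref{ons} cannot be lowered.

\begin{thm}[Less than one third does not]\label{T2}
Let $d\in\{2,3\}$, $g>0$, $\beta\equiv1$, $\rho\le1/40$, and $0<s<1/3$. For every $R\ge1$ there is a smooth solution of \eqref{euler} on an interval $[0,T]$ with $T\le1/R$ such that
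\begin{enumerate}
\item[(i)] $\|h_0-1\|_{H^m}+\|u_0\|_{H^m(\cC_9(0))}+\|u_0\|_{L^2(\Omega(0))}\le1/R$;
\item[(ii)] $\omega=0$ for $x_d>3/4$, and $|h-1|+|a-g|\le1/R$, throughout $[0,T]$;
\item[(iii)] $\sup_{[0,T]}\|u\|_{W^{s,3}}\le1/R$;
\item[(iv)] $\|h(T)-1\|_{H^m}\ge R$.
\end{enumerate}
The statement also holds with {\rm(iii)} replaced by
\begin{enumerate}
\item[(iii$'$)] $\int_0^T\bigl(\|u\|_{L^\infty}+\|u\|_{W^{s,3}}^3\bigr)\,dt\le1/R$.
\end{enumerate}
\end{thm}

In the plane, the conservation of vorticity supplies the hypotheses of Theorem~\ref{T1}. This gives a free-boundary counterpart, for $p>2$, of the existence theorem of DiPerna and Majda \cite{DM}.

\begin{thm}[Existence with unbounded vorticity]\label{T3}
Let $d=2$, $g>0$, and $2<p<\infty$. Let $h_0\in H^m$ satisfy $|h_0-\beta|<\rho/2$. Let $u_0\in W^{1,p}(\Omega(0))\cap H^m(\cC_{10}(0))$ be divergence-free and tangent to $\Gamma_0$, and suppose that $\min a(0)>0$. Then \eqref{euler} has a solution on some interval $[0,T]$, $T>0$, with $u,P\in L^\infty_tW^{1,p}_x$, $\p_tu\in L^\infty_tL^p_x$, $\cN\in L^\infty(0,T)$, and $a$ bounded below by a positive constant.
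\end{thm}

We note the limits of these statements. Near the surface we use $H^4$ rather than the optimal regularity of \cite{WZZZ,IPTT}. In three dimensions Theorem~\ref{T1} is an a~priori estimate and not an existence theorem. Optimality is proved in the scale $W^{s,3}$, and we leave it open in the H\"older scale. Uniqueness is not claimed in Theorem~\ref{T3}.

We rely on two known facts. The first is elliptic regularity (see \cite{ABZ,La,WZZZ}). If $k\ge3$, $2\le\sigma\le k$, $h\ge\rho$, and $\p_df=0$ on $\Gamma_0$, then
\begin{equation}\label{ell}
 \|f\|_{H^\sigma(\Omega)}\le C(\|h\|_{H^k})\bigl(\|\Delta f\|_{H^{\sigma-2}(\Omega)}+\|f|_{\Gamma_1}\|_{H^{\sigma-1/2}(\T^{d-1})}\bigr).
\end{equation}
The second is the local theory for smooth data, which we need only in the plane.

\begin{lemma}[Smooth planar solutions]\label{Lcont}
Let $d=2$ and $g>0$. Smooth data with $\min h_0>0$ and $\min a(0)>0$ generate a unique local smooth solution. It extends beyond a finite time $T$ if $\sup\cN<\infty$, $\inf a>0$, and $|h-\beta|\le\rho$ on $[0,T)$.
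\end{lemma}

Indeed, by \cite[Theorems~1.1 and~1.3]{WZZZ} the solution exists, and it stays smooth as long as $a$ and $h$ are bounded below by positive constants, the curvature is bounded in $L^2\cap L^q$ for some $q>2$, and $u$ is bounded in $W^{1,\infty}$. (These theorems are written for $x'\in\R$; we use their horizontally periodic form, which has the same proof.) Only the Lipschitz bound below the collar has to be checked, and it follows from Wolibner's classical argument. The vorticity is bounded, so $u$ is log-Lipschitz. Hence the transported vorticity remains H\"older continuous up to time $T$, and Schauder estimates bound $\na u$.

\subsection{Sketch of the proofs}

For Theorem~\ref{T1} we localize the energy estimate to the collar. The only term which feels more of the interior than its energy is $\p_ta$. The interior contributes to $a$ through moments $\int\Theta_{ij}u_iu_j$ with smooth $\Theta$, whose time derivatives contain $\int\Theta_{ij}u_i\p_jP$. The pressure is twice as regular as the velocity \cite{I,CDF}, so this integral is under control when $s+2s\ge1$.

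For Theorem~\ref{T2} we submerge a Kirchhoff ellipse of diameter about $\ell$ and circulation about $\delta$, and we cancel its circulation by a ring of opposite vorticity. The ellipse rotates with frequency $\nu\sim\delta\ell^{-2}$. The velocity it induces at the surface is of the tiny size $\delta\ell^2$, but the acceleration is of size $\delta^2$. A surface wave of wavenumber $\lambda$ therefore obeys, approximately, the Mathieu equation
\[
 \ddot y+\lambda\bigl(g+c\,\delta^2\cos2\nu t\bigr)y=0 .
\]
When $g\lambda=\nu^2$, it grows at the rate $\delta^2\nu\sim\delta^3\ell^{-2}$, which is the size of $\|u\|_{W^{1/3,3}}^3$. The main difficulty is that the ellipse has to keep its phase for about $\delta^{-2}$ revolutions, far longer than a Gronwall argument permits. Lemma~\ref{Lell} provides this. We then detect the growth in the full nonlinear system by testing the top-order equations against oscillating divergence-free fields.

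\section{Proof of Theorem~\ref{T1}: the a~priori estimate}\label{S2}

In this section constants may depend on $K,b,m,g,\beta,\rho$, and $C(\cdot)$ stands for a nondecreasing function. We work on a time interval on which
\begin{equation}\label{stand}
 \|u\|_{L^2}\lec1,\qquad |h-\beta|\le\rho,\qquad a\ge b/2 .
\end{equation}
The first bound always holds, by the conservation of energy. Steps~2--4 use nothing but \eqref{stand}, and they will be applied again in Section~\ref{S3}. We abbreviate $\cW=\|u\|_{W^{1/3,3}}$.

\step{1} We show in Section~\ref{Slayer} that, if $\varepsilon$ is small, each of (a) and (b) implies
\begin{equation}\label{layer}
 \|u\|_{H^m(\cL_{3,8})}\lec1 .
\end{equation}

\step{2} We show in Section~\ref{Spress} that
\begin{equation}\label{press}
 \|P\|_{H^m(\cC_7)}+\|\p_tu\|_{H^{m-1}(\cC_7)}+\|\p_th\|_{H^{m-1}}\le C(\cN)
\end{equation}
and
\begin{equation}\label{at}
 \|\p_ta\|_{L^\infty}\le C(\cN)+C(\|h\|_{H^3})\,\cW^3 .
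\end{equation}

\step{3} We derive an energy inequality in the collar.

Let $z=x_d-h$, and let $\chi=\chi(z)$ be a smooth cutoff equal to $1$ for $z\ge-5\rho$ and to $0$ for $z\le-6\rho$. Then
\[
 \cC_4\subset S':=\{-5\rho<z<0\}\subset S:=\{-6\rho<z<0\}\subset\cC_7 .
\]
In the coordinates $(x',z)$ the coordinate vector fields are $Z_i=\p_i+(\p_ih)\p_d$, $i<d$, and $\p_d$. For a horizontal multi-index $\alpha$ with $|\alpha|=m$, we introduce Alinhac's good unknowns \cite{A,MR},
\[
 Y=\p^\alpha h,\qquad V=Z^\alpha u-Y\p_du,\qquad Q=Z^\alpha P-Y\p_dP .
\]
We show in Section~\ref{Stan} that
\begin{equation}\label{good}
\begin{aligned}
 &D_tV+\na Q=R_1,\quad\div V=R_2&&\text{in }S,\\
 &Q=aY,\quad(\p_t+u'\cdot\na)Y=V\cdot N+R_3&&\text{on }\Gamma_1,
\end{aligned}
\end{equation}
where $u'$ is the horizontal velocity and
\begin{equation}\label{goodb}
 \|(V,Q,R_1,R_2)\|_{L^2(S)}+\|R_3\|_{L^2(\T^{d-1})}\le C(\cN).
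\end{equation}
From this we deduce that the energy
\[
 \cE=\sum_{|\alpha|=m}\Bigl(\|\chi V\|_{L^2}^2+\int_{\T^{d-1}}aY^2\Bigr)+\|h\|_{H^{m-1}}^2+\sum_{j\le m-1}\bigl(\|\chi\na^ju\|_{L^2}^2+\|\chi\na^j\omega\|_{L^2}^2\bigr)
\]
satisfies $\cE\le C(\cN)$ and
\begin{equation}\label{energy}
 \frac{d\cE}{dt}\le C(\cN)+C(\|h\|_{H^3})\,\cW^3\,\cE .
\end{equation}

\step{4} We show in Section~\ref{Sdc} that
\begin{equation}\label{coer}
 \cN\le C(\cE)+\|u\|_{H^m(\cL_{3,8})}.
\end{equation}

\step{5} We conclude by continuity.

We have $\cE(0)\le E_0$ for a constant $E_0$. Choose $M$ so that, by \eqref{layer} and \eqref{coer}, the bound $\cE\le2E_0+1$ forces $\cN\le M/2$. Consider the largest interval $[0,T_1]\subset[0,T]$ on which $\cN\le M$ and \eqref{stand} hold. On it, \eqref{ons}, \eqref{press}, \eqref{at}, and \eqref{energy} give
\[
 \cE\le(E_0+C(M)\varepsilon)e^{C(M)\varepsilon},\qquad |a-a(0)|+|h-h_0|\le C(M)\varepsilon .
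\]
For small $\varepsilon$ we get $\cN\le M/2$, $a\ge3b/4$, and $|h-\beta|\le3\rho/4$. Thus $T_1=T$, and Theorem~\ref{T1} follows once Steps~1--4 are verified.

\subsection{Estimate in the layer}\label{Slayer}

Under (b) the velocity is harmonic in $\cL_{2,9}$, so \eqref{layer} follows from its $L^2$ bound. Assume (a), and lift the flow periodically to $\R^d$. For $x\in\cL_{2,9}$ let
\[
 \sigma(t,x)=\dist(x,\p\cL_{2,9})-\int_0^t\Lambda,
\]
with $\Lambda\ge4\|u\|_{L^\infty}$ to be chosen. Where $\sigma>0$, put $B=B(x,\sigma/4)$ and
\[
 y_1=\sigma|\omega(t,x)|,\qquad y_2=\sigma^{m-d/2}\|\na^{m-1}\omega\|_{L^2(B)},\qquad y(t)=\sup_{\sigma>0}\max(y_1,y_2).
\]
Then $y_*:=y(0)+1\lec1$.

The scaled norm $[f]_B=\sum_{j\le m-1}\sigma^{j-d/2}\|\na^jf\|_{L^2(B)}$ dominates the supremum and satisfies the product estimates of $H^{m-1}$, uniformly in $\sigma$. The doubled ball $2B$ is covered by a bounded number of balls of radius $\sigma/8$ with centers in $2B$, and at these centers the function $\sigma$ is at least $\sigma(t,x)/2$. Interpolation therefore gives $[\omega]_{2B}\lec y/\sigma$, and the interior div-curl estimate gives $[\na u]_B\lec(y+\|u\|_{L^\infty})/\sigma$. Recall that $D_t\omega=\omega\cdot\na u$ for $d=3$ and $D_t\omega=0$ for $d=2$. Hence
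\[
 |D_t\omega(t,x)|+\sigma^{m-1-d/2}\|D_t\na^{m-1}\omega\|_{L^2(B)}\lec\sigma^{-2}(y+\|u\|_{L^\infty})\,y .
\]
Along a particle path, $\sigma$ decreases at a rate at least $\Lambda/2$. For fixed $x$, the radius of $B$ decreases at the rate $\Lambda/4\ge\|u\|_{L^\infty}$, so no fluid enters $B$. Consequently the rate of change of $y_1$ along a particle path, and that of $y_2$ at fixed $x$, are at most
\[
 \sigma^{-1}\Bigl(-\tfrac12\Lambda y_i+C_1(y+\|u\|_{L^\infty})\,y\Bigr),\qquad i=1,2,
\]
for some $C_1\ge1$. Take $\Lambda=4C_1(y_*+\|u\|_{L^\infty})$. If $y$ reached $y_*$ for a first time, this value would be attained by $y_1$ or $y_2$ at a point with $\sigma>0$, since the solution is smooth and periodic. The above rate would be negative there, which is impossible. Thus $y\le y_*$.

Finally, $\int_0^T\Lambda\lec\varepsilon$. For small $\varepsilon$, the function $\sigma$ is therefore bounded below on a fixed neighborhood of $\overline{\cL_{3,8}}$, and $\omega$ is bounded in $H^{m-1}$ there. The interior div-curl estimate and $\|u\|_{L^2}\lec1$ give \eqref{layer}.

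\subsection{Pressure estimates}\label{Spress}

Let $\zeta=\zeta(r)$ be smooth, with $\zeta=0$ for $r\le2\rho$ and $\zeta=1$ for $r\ge3\rho$. We regard the reflected field $v=\zeta u$, extended by zero, as a field on the torus $\mathbb X=\T^{d-1}\times\R/(4\max\beta)\mathbb Z$. Split
\[
 P=P_1+P_2,\qquad P_2=(-\Delta_{\mathbb X})^{-1}\p_i\p_j(v_iv_j).
\]
The function $P_2$ is even in $x_d$, so
\begin{equation}\label{P1}
 -\Delta P_1=\p_i\p_j\bigl((1-\zeta^2)u_iu_j\bigr)\ \text{ in }\Omega,\qquad P_1=gh-P_2\ \text{ on }\Gamma_1,\qquad\p_dP_1=0\ \text{ on }\Gamma_0 .
\end{equation}
The Green function of $\mathbb X$ is smooth off the diagonal. Hence, for $|r(x)|\le\rho$, every derivative of $P_2$ has the form
\begin{equation}\label{mom}
 \p^\alpha P_2(x)=\int_{\mathbb X}\Theta_{ij}v_iv_j\,dy,
\end{equation}
where $\Theta$ is symmetric, independent of time, and bounded in every $C^k(\mathbb X)$ uniformly in $x$. In particular, these derivatives are $O(\|u\|_{L^2}^2)$. Next, $v\otimes v$ is bounded in $L^1(\mathbb X)$, and by $C(\cN)$ in $H^m(\{r<8\rho\})$, so interior regularity gives $\|P_2\|_{H^m(\cC_7)}\le C(\cN)$. The source in \eqref{P1} is supported in $\overline{\cC_3}$, so \eqref{ell} gives $\|P_1\|_{H^m(\Omega)}\le C(\cN)$. Together with \eqref{euler}, this proves \eqref{press}.

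For \eqref{at} we need the double regularity of the pressure,
\begin{equation}\label{double}
 \|P_2\|_{B^{2/3}_{3/2,3/2}(\mathbb X)}\lec\|v\|_{B^{1/3}_{3,3}(\mathbb X)}^2+\|\div v\|_{L^3}^2\lec\cW^2 .
\end{equation}
The second inequality holds because $B^{1/3}_{3,3}=W^{1/3,3}$ and $\div v=u\cdot\na\zeta$. The first is contained in \cite{CDF} when $\div v=0$, and we include a proof. Let $\Delta_k$, $S_k$ be Littlewood-Paley projections, set $c_k=2^{k/3}\|\Delta_kv\|_{L^3}$, and apply Bony's decomposition to $v_iv_j$. The remainder contributes at most $C\sum_{l\ge k-C}2^{-2(l-k)/3}c_l^2$ to $2^{2k/3}\|\Delta_kP_2\|_{L^{3/2}}$. The two paraproducts contribute equally, and each of their terms can be written as
\[
 \p_i\p_j(S_{k-3}v_i\,\Delta_kv_j)=\p_i\bigl(\p_jS_{k-3}v_i\,\Delta_kv_j+S_{k-3}v_i\,\Delta_k\div v\bigr).
\]
This has frequency about $2^k$. After applying $2^{2k/3}(-\Delta)^{-1}$, its $L^{3/2}$ norm is at most a constant times
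\[
 c_k\sum_{l\le k}2^{-2(k-l)/3}c_l+2^{-k/3}\|v\|_{L^3}\|\div v\|_{L^3}.
\]
Taking $\ell^{3/2}$ norms in $k$ yields \eqref{double}.

We now differentiate \eqref{mom} in time and use the Euler equations, obtaining
\[
 \p_t\p^\alpha P_2(x)=\int\p_k(\zeta^2\Theta_{ij})u_iu_ju_k-2\int\zeta\Theta_{ij}v_i\,\p_jP_1-2\int\zeta\Theta_{ij}v_i\,\p_jP_2 .
\]
The first term is $O(\cW^3)$ and the second is bounded by $C(\cN)$. The third is $O(\cW^3)$ by \eqref{double} and the duality of $B^{1/3}_{3,3}$ and $B^{-1/3}_{3/2,3/2}$. Therefore
\begin{equation}\label{P2t}
 \|\p_tP_2\|_{C^3(\{|r|\le\rho\})}\le C(\cN)+C\cW^3 .
\end{equation}
Differentiating the boundary condition gives $\p_tP_1=a\,\p_th-\p_tP_2$ on $\Gamma_1$. By \eqref{press} and $m\ge4$, both $\|a\,\p_th\|_{H^{5/2}}$ and $\|\Delta\p_tP_1\|_{H^1}$ are at most $C(\cN)$. Thus \eqref{ell} with $\sigma=k=3$ and \eqref{P2t} give
\[
 \|\na\p_tP_1\|_{L^\infty}\le C(\cN)+C(\|h\|_{H^3})\cW^3 .
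\]
Since $\p_ta=-\p_d\p_tP-\p_d^2P\,\p_th$ on $\Gamma_1$, we obtain \eqref{at}.

\subsection{Tangential estimates}\label{Stan}

For $k\le m$, the $H^k$ norms on $S$ or $S'$ in the coordinates $x$ and $(x',z)$ are equivalent, with constants $C(\|h\|_{H^m})$. We use the product rule
\begin{equation}\label{prod}
 \|f_1f_2\|_{L^2}\lec\|f_1\|_{H^i}\|f_2\|_{H^j},\qquad i,j\ge0,\quad i+j\ge2,
\end{equation}
in the latter coordinates and on $\T^{d-1}$. It shows that $[Z^\alpha;f_1,f_2]:=Z^\alpha(f_1f_2)-f_1Z^\alpha f_2-f_2Z^\alpha f_1$ is bounded in $L^2$ by $C\|f_1\|_{H^{m-1}}\|f_2\|_{H^{m-1}}$.

Let $\p$ be any of $\p_t,\p_1,\dots,\p_d$. The field $\p+(\p h)\p_d$ commutes with $Z^\alpha$, and so does $\p_d$. Hence
\[
 Z^\alpha\p f=\p\bigl(Z^\alpha f-Y\p_df\bigr)+Y\,\p\p_df-[Z^\alpha;\p h,\p_df].
\]
Take $f=u$, or take $f=P$ and a spatial derivative $\p$. By \eqref{press} and $H^{m-2}\subset L^\infty$, the last two terms are bounded in $L^2(S)$ by $C(\cN)$. By \eqref{prod}, the same holds for $Z^\alpha(u_j\p_ju)-u_jZ^\alpha\p_ju$. Applying $Z^\alpha$ to the Euler equations thus gives the first line of \eqref{good}. On $\Gamma_1$ we have $Z^\alpha P=gY$, that is, $Q=aY$. Applying $\p^\alpha$ to $\p_th=u\cdot N$ gives the last equation, with $R_3=Y\p_du\cdot N+[Z^\alpha;u_j,N_j]$. This proves \eqref{good} and \eqref{goodb}.

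We test the equation for $V$ with $\chi^2V$. Since $D_t\chi$ and $\na\chi$ are bounded by $C(\cN)$, we obtain, up to errors bounded by $C(\cN)$,
\[
 \frac{d}{dt}\|\chi V\|_{L^2}^2\simeq-2\int_{\T^{d-1}}Q\,V\cdot N\simeq-2\int_{\T^{d-1}}aY(\p_t+u'\cdot\na)Y\simeq-\frac d{dt}\int_{\T^{d-1}}aY^2+\int_{\T^{d-1}}\p_ta\,Y^2 .
\]
The last step uses $\|\div(au')\|_{L^\infty}\le C(\cN)$. For $j\le m-1$, the fields $D_t\na^ju$ and $D_t\na^j\omega$ are bounded in $L^2(S)$ by $C(\cN)$, by the Euler and vorticity equations, \eqref{press}, and \eqref{prod}. So the remaining terms of $\cE$ have derivatives bounded by $C(\cN)$. Now \eqref{energy} follows from \eqref{at} and $a\ge b/2$.

\subsection{Div-curl estimates}\label{Sdc}

The norms $\|h\|_{H^m}$, $\|u\|_{H^{m-1}(S')}$, and $\|\omega\|_{H^{m-1}(S')}$ are at most $C(\cE)$. So is $\|Z^\alpha u\|_{L^2(S')}$ for $|\alpha|=m$, because $Z^\alpha u=V+Y\p_du$. With $Z=(Z_1,\dots,Z_{d-1},0)$ we have $\na=Z+N\p_d$, whence
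\[
 N\cdot\p_du=-Z\cdot u,\qquad N\times\p_du=\omega-Z\times u .
\]
Thus $\p_du=A_1(\na h)Zu+A_2(\na h)\omega$ with smooth $A_1,A_2$. Apply $Z^\alpha\p_d^j$ with $|\alpha|+j=m-1$. By \eqref{prod}, the terms in which a derivative falls on $A_1$ or $A_2$ are bounded by $C(\|h\|_{H^m})\|u\|_{H^{m-1}(S')}$. Therefore
\[
 \|Z^\alpha\p_d^{j+1}u\|_{L^2(S')}\le C(\cE)\bigl(1+\|ZZ^\alpha\p_d^ju\|_{L^2(S')}\bigr).
\]
Induction on $j$ gives $\|u\|_{H^m(S')}\le C(\cE)$. As $\cC_8\subset S'\cup\cL_{3,8}$, this proves \eqref{coer}.

\section{Proof of Theorem~\ref{T2}: norm inflation}\label{S3}

A planar solution is also a three-dimensional solution that does not depend on one horizontal variable, and the norms in Theorem~\ref{T2} are then equivalent. So let $d=2$. We write $\eta=h-1$, $\na^\perp=(-\p_2,\p_1)$, and $\cK(x)=x^\perp/(2\pi|x|^2)$, and we identify $\R^2$ with $\mathbb C$ when convenient.

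\step{1} We show that a Kirchhoff ellipse keeps its phase under a weak perturbation.

For $0<q<1$ and $\alpha\in\R$, the map
\[
 X(n,\vartheta)=e^{i\alpha}\Bigl(\frac{1+2n}{1-q^2}\Bigr)^{1/2}\bigl(e^{i\vartheta}+qe^{-i\vartheta}\bigr),\qquad n\ge-\tfrac12,\quad\vartheta\in\T,
\]
defines coordinates in the plane with the area element $dn\,d\vartheta$. The set $E_{q,\alpha}=\{n<0\}$ is an ellipse of area $\pi$. As a vortex patch it rotates with the angular velocity $\nu_q=(1-q^2)/4$. Put $\nu_*=\nu_{1/4}$ and
\[
 \mathsf B(f)=\frac{i}{2\pi}\iint\frac{y-y'}{\bar y-\bar y'}\,f(y)f(y')\,dy\,dy' .
\]

\begin{lemma}\label{Lell}
There are $c,C>0$ with the following property. Let $\tau_*\ge1$ and $0<\mu\le c\tau_*^{-3}$. Let $\varpi$ be a smooth compactly supported solution of
\[
 \p_\tau\varpi+(\cK*\varpi+\tilde w)\cdot\na\varpi=0
\]
on $[0,\tau_1]\subset[0,\tau_*]$, with $\int y\,\varpi\,dy=0$ at all times. Assume that $\tilde w$ is smooth and divergence-free near $\supp\varpi$, and that $|\tilde w|\le\mu$ on $\supp\varpi$. Assume that $\varpi(0)$ is the convolution of $1_{E_{1/4,0}}$ with a nonnegative radial mollifier of radius at most $\mu$. Then, on $[0,\tau_1]$,
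\[
 \supp\varpi\subset B(0,2),\qquad\Bigl|\mathsf B(\varpi)-\frac{i\pi}8e^{2i\nu_*\tau}\Bigr|\le C(\mu\tau_*^3)^{1/2}.
\]
\end{lemma}

The proof is in Section~\ref{Sell}.

\step{2} We choose the initial data.

Fix $\theta\in(0,2/3)$, $\varepsilon\in(0,1]$, and $L\ge1$. For small $\ell>0$ set
\[
 \delta=\ell^\theta,\quad\kappa=\delta\ell^2,\quad\nu=\nu_*\delta\ell^{-2},\quad\lambda=\nu^2/g,\quad\gamma=\delta^3\ell^{-2},\quad T_0=L/\gamma .
\]
We let $\ell\to0$ along the sequence for which $\lambda$ is an integer. Since $0<\theta<2/3$,
\begin{equation}\label{par}
\begin{gathered}
 \gamma\to\infty,\qquad\nu/\gamma\to\infty,\qquad\ell^4\delta^{-6}\to0,\\
 \kappa^{1/2}+\lambda^{-1}=o(\delta^2),\qquad T_0\delta^2=o(\kappa^{1/4}),\qquad\lambda^{-4}=o(\kappa).
\end{gathered}
\end{equation}
From now on the symbols $\lec$, $O$, and $o$ are uniform in time, and may depend on $L$ and on the number $M$ introduced below. Constants independent of $\ell,\varepsilon,L,M$ are denoted by $C_0$ and $c_0$.

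Let $G$ be the Green function of $\Delta$ on $\T\times(0,1)$ with the Dirichlet condition at $x_2=0$ and the Neumann condition at $x_2=1$, extended evenly across $x_2=1$. We write $Gf=\int G(\cdot,y)f(y)\,dy$. Let $x_*=(0,1/2)$. Fix a smooth function $\varsigma$, radial about $x_*$ and supported in $\{1/8<|x-x_*|<1/6\}$, with $\int\varsigma=-\pi$. Let $\varpi_0$ be $1_{E_{1/4,0}}$ mollified at the scale $\ell^4$. The initial vorticity is the sum of a core and a shield,
\[
 \omega_c(0,x)=\delta\ell^{-2}\varpi_0\bigl((x-x_*)/\ell\bigr),\qquad\omega_s(0)=\delta\varsigma,
\]
and the data are
\[
 u_0=\na^\perp G\bigl(\omega_c(0)+\omega_s(0)\bigr),\qquad\eta_0=\varepsilon\lambda^{-m}\cos\lambda x_1 .
\]

\step{3} We show in Section~\ref{Sback} that
\begin{equation}\label{data}
 \|u_0\|_{H^m(\cC_9(0))}+\|u_0\|_{L^2}\to0,
\end{equation}
and that there is $M=M(L)$ such that, for small $\ell$, the solution is smooth on $[0,T_0]$, with $\cN\le M$ and $\supp\omega\subset\overline B(x_*,1/5)$. Moreover,
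\begin{gather}
 \|\eta\|_{H^2}+\|u\|_{W^{1,\infty}(\cC_8)}\lec\kappa^{1/2},\label{small}\\
 \|u\|_{L^\infty}\lec\delta/\ell,\qquad\|u\|_{W^{s,3}}\le C_0\delta\ell^{-1/3-s}+o(1)\quad\text{for each }s\in(0,\tfrac13],\label{size}\\
 a=g+\delta^2\Re\bigl(F(x_1)e^{2i\nu t}\bigr)+o(\delta^2)\quad\text{in }L^\infty .\label{aexp}
\end{gather}
Here $F\in C^\infty(\T;\mathbb C)$ is a fixed function such that $\Re(iF)>0$ on some interval.

\step{4} We show in Section~\ref{Sres} that
\begin{equation}\label{growth}
 \limsup_{\ell\to0}\ \sup_{[0,T_0]}\|\p_1^m\eta\|_{L^2}\ge c_0\varepsilon e^{c_0L}.
\end{equation}

\step{5} We choose the parameters.

Given $R$, first fix $\varepsilon$ so that $\|\eta_0\|_{H^m}\le1/(2R)$, and then $L$ so that $c_0\varepsilon e^{c_0L}>R$. By \eqref{growth} there are arbitrarily small $\ell$ for which (iv) holds at some time $T\le T_0$, and $T_0\to0$. Statements (i) and (ii) follow from Step~3. If $\theta\in(1/3+s,2/3)$, then \eqref{size} gives (iii). If instead $\theta=1/4$, then \eqref{size} gives
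\[
 \int_0^{T_0}\bigl(\|u\|_{L^\infty}+\|u\|_{W^{s,3}}^3\bigr)\,dt\lec\ell\delta^{-2}+\ell^{1-3s}+o(1)\to0,
\]
which is (iii$'$). It remains to verify Steps~1, 3, and~4.

\subsection{Proof of Step~1}\label{Sell}

The coercivity estimate below is a version of the variational principle of Wan \cite{Wa} and Tang \cite{T}; see also \cite{CJ}. We combine it with the equation for the second moments, which underlies the model of \cite{MZS}, in order to control the phase and the support.

Define
\[
 \mathsf E(f)=-\frac1{4\pi}\iint\log|y-y'|\,f(y)f(y'),\qquad\mathsf I(f)=\int|y|^2f,\qquad\mathsf m(f)=\int y^2f,
\]
where $y^2$ is the complex square, and let $\mathsf H_q=\mathsf E+\frac12\nu_q\mathsf I$. On $1_{E_{q,\alpha}}$ these functionals take the values
\begin{equation}\label{values}
 \mathsf E=\frac\pi{16}+\frac\pi8\log(1-q^2),\quad\mathsf I=\frac\pi2\,\frac{1+q^2}{1-q^2},\quad\mathsf m=\frac{\pi qe^{2i\alpha}}{1-q^2},\quad\mathsf B=\frac{i\pi q}2e^{2i\alpha}=2i\nu_q\mathsf m .
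\end{equation}
In particular, $q'=q$ is a critical point of $q'\mapsto\mathsf H_q(1_{E_{q',\alpha}})$.

We have $0\le\varpi\le1$ and $\int\varpi=\pi$. Define $q(\tau)$ and $\alpha(\tau)$ continuously by $\mathsf m(\varpi)=\mathsf m(1_E)$, where $E=E_{q,\alpha}$, starting from $q(0)=1/4$ and $\alpha(0)=0$. Put
\[
 f=\varpi-1_E,\qquad J=\int|n||f| .
\]
Then $nf\ge0$, $|f|\le1$, and
\begin{equation}\label{orth}
 \int y^kf=0,\qquad k=0,1,2 .
\end{equation}
Let $\sigma_\pm(\vartheta)=\int_{\pm n>0}|f|\,dn$. From $|f|\le1$ we get
\begin{equation}\label{bath}
 \int_\T(\sigma_+^2+\sigma_-^2)\,d\vartheta\le2J,\qquad\|f\|_{L^1}\lec J^{1/2}.
\end{equation}
Let $\psi=-\frac1{2\pi}\log|\cdot|*1_E+\frac12\nu_q|y|^2+\text{const}$. By Kirchhoff's formula, $\psi=-\nu_qn$ in $E$ for a suitable constant. Since $\psi$ is $C^1$, there is $n_0>0$ such that, whenever $|q-1/4|\le1/20$,
\begin{equation}\label{psi}
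 \{n\le n_0\}\subset B(0,2),\qquad\tfrac15\le-\psi/n\le\tfrac3{10}\quad\text{on }\{n\le n_0\}.
\end{equation}
We argue by continuity, assuming that
\begin{equation}\label{boot0}
 |q-1/4|\le1/20,\qquad J\le J_0,\qquad\supp\varpi\subset\{n\le n_0\},
\end{equation}
where $J_0$ is a small constant. Implicit constants in this subsection are absolute.

\subsubsection{Coercivity}
We claim that, for small $J_0$,
\begin{equation}\label{coerE}
 \mathsf H_q(1_E)-\mathsf H_q(\varpi)=-\int\psi f-\mathsf E(f)\ge J/50 .
\end{equation}
By \eqref{psi}, $-\int\psi f\ge J/5$, so we have to bound $\mathsf E(f)$. Let $n_1=J^{1/8}$, $f'=f1_{|n|\le n_1}$, and $\sigma(\vartheta)=\int f'\,dn$. We have $\|f-f'\|_{L^1}\le J/n_1$. The logarithmic potentials of $f$ and $f'$ are bounded on $B(0,2)$ by $C\|f\|_{L^2}\lec J^{1/4}$. Hence $\mathsf E(f)=\mathsf E(f')+o(J)$ as $J\to0$.

For $|n|,|n'|\le n_1$, the distances $|X(n,\vartheta)-X(n',\vartheta')|$ and $|X(0,\vartheta)-X(0,\vartheta')|$ are both $\gtrsim|\vartheta-\vartheta'|$, and they differ by $O(n_1)$. Their logarithms thus differ by at most $\log(1+Cn_1/|\vartheta-\vartheta'|)$, a kernel whose $L^1(\T)$ norm tends to zero. By Young's inequality and \eqref{bath},
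\[
 \mathsf E(f)=-\frac1{4\pi}\iint\log|X(0,\vartheta)-X(0,\vartheta')|\,\sigma(\vartheta)\sigma(\vartheta')\,d\vartheta\,d\vartheta'+o(J).
\]
The distance in this integral is a constant multiple of $|e^{i\vartheta}-e^{i\vartheta'}|\,|1-qe^{-i(\vartheta+\vartheta')}|$, so
\[
 -\log|X(0,\vartheta)-X(0,\vartheta')|=\text{const}+\sum_{k\ge1}\frac{\cos k(\vartheta-\vartheta')+q^k\cos k(\vartheta+\vartheta')}k .
\]
The quadratic form is therefore diagonal in the basis $\cos k\vartheta$, $\sin k\vartheta$ of $L^2(\T)$, with the eigenvalues $(1\pm q^k)/(4k)$ for $k\ge1$. By \eqref{orth}, $\int\sigma X(0,\cdot)^k\,d\vartheta=O(J/n_1)$ for $k\le2$. The real and imaginary parts of these powers span the trigonometric polynomials of degree at most two, so the modes $k\le2$ contribute $O(J^2/n_1^2)=o(J)$. Also $\sigma^2\le\sigma_+^2+\sigma_-^2$, because $nf\ge0$. Using \eqref{bath} for the modes $k\ge3$, we arrive at
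\[
 \mathsf E(f)\le\frac{1+q^3}6J+o(J).
\]
Since $q\le0.3$, the right side is at most $0.18J$ for small $J$, and \eqref{coerE} follows.

\subsubsection{Shape and phase}
The functionals $\mathsf E$ and $\mathsf I$ are conserved when $\tilde w=0$, and in general their derivatives are $O(\mu)$. Their values on $\varpi$ thus differ from those on $1_{E_{1/4,0}}$ by $O(\mu\tau_*)$. By \eqref{coerE} and the criticality noted after \eqref{values},
\[
 J\lec\mu\tau_*+|q-1/4|^2 .
\]
The function $|y|^2$ is a linear combination of $1$, $n$, and $\Re(e^{-2i\alpha}y^2)$, so \eqref{orth} gives $|\mathsf I(f)|\lec J$. By \eqref{values}, this implies $|q-1/4|\lec J+\mu\tau_*$. For small $J_0$ we conclude that
\begin{equation}\label{Jb}
 J+|q-1/4|\lec\mu\tau_* .
\end{equation}
Since $\cK(y)=i/(2\pi\bar y)$, symmetrization gives $\frac d{d\tau}\mathsf m(\varpi)=\mathsf B(\varpi)+O(\mu)$. The kernel of $\mathsf B$ is bounded, so $\mathsf B(\varpi)=\mathsf B(1_E)+O(J^{1/2})$. By \eqref{values} and \eqref{Jb},
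\begin{equation}\label{phase}
 |\dot q|+|\dot\alpha-\nu_q|\lec(\mu\tau_*)^{1/2}.
\end{equation}
Hence $|\alpha-\nu_*\tau|\lec(\mu\tau_*^3)^{1/2}$, which gives the asserted estimate for $\mathsf B(\varpi)$.

\subsubsection{Support}
We have $\cK*1_E=-\na^\perp\psi+\nu_qy^\perp$ and $\p_\alpha\psi=-y^\perp\cdot\na\psi$. So, along the path of a particle in $\supp\varpi$ lying outside $\overline E$,
\[
 \frac{d\psi}{d\tau}=(\cK*f+\tilde w)\cdot\na\psi+(\nu_q-\dot\alpha)\,y^\perp\cdot\na\psi+\dot q\,\p_q\psi .
\]
Suppose that the particle is in $\{n_0/2\le n\le n_0\}$. Split $f$ at $n=n_0/4$, and use $\|\cK*f_1\|_{L^\infty}\lec\|f_1\|_{L^1}^{1/2}\|f_1\|_{L^\infty}^{1/2}$ for the outer part $f_1$. At the particle this gives
\[
 |\cK*f|\lec\|f\|_{L^1}+\|f1_{n>n_0/4}\|_{L^1}^{1/2}\lec J^{1/2}.
\]
By \eqref{Jb} and \eqref{phase}, $\psi$ changes by $O((\mu\tau_*^3)^{1/2})$ while the particle stays in this region. By \eqref{psi}, crossing the region requires a change of at least $n_0/20$. For small $c$ no particle crosses it. Together with \eqref{Jb}, this improves all of \eqref{boot0} and proves Lemma~\ref{Lell}.

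\subsection{Proof of Step~3}\label{Sback}

Let $\omega_c$ and $\omega_s$ be the transported core and shield, and let $x_c=(\pi\delta)^{-1}\int x\,\omega_c$. Put
\[
 \cA=\{1/9\le|x-x_*|\le1/5\},\qquad\Sigma=\{|x_2-1|\le1/4\},\qquad u_r=\na^\perp G\omega .
\]
Suppose that $\supp\omega\subset\overline B(x_*,1/5)$ and $|\eta|\le\rho$. In $\Sigma$ the field $u_r$ is curl-free, and it is vertical on $x_2=1$. So $u_r=\na\phi_r$ there, with $\phi_r$ periodic and $\phi_r=0$ on $x_2=1$. By Kelvin's theorem, the circulation of $u$ along $\Gamma_1$ remains zero. Therefore
\[
 u=u_r+\na\phi,
\]
where $\phi$ is periodic and harmonic in $\Omega(t)$, $\p_2\phi=0$ on $\Gamma_0$, and $\na\phi=0$ at $t=0$. After adding a function of time to $\phi$, Bernoulli's law reads
\begin{equation}\label{bern}
 P=g-\p_t(\phi+\phi_r)-\tfrac12|u|^2\ \text{ in }\cC_9,\qquad\p_t\phi=-g\eta-\p_t\phi_r-\tfrac12|u|^2\ \text{ on }\Gamma_1 .
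\end{equation}

We compare $u$ with $\bar u=\delta\,\na^\perp G(\pi\mathrm D+\varsigma)$, where $\mathrm D$ is the unit point mass at $x_*$. The measure $\pi\mathrm D+\varsigma$ is radial and has mean zero. Thus, in $\{0<x_2\le5/4\}$, the field $\bar u$ is circular, vanishes outside $B(x_*,1/6)$, and equals $\pi\delta\cK(x-x_*)$ in $B(x_*,1/8)$. In particular $\bar u\cdot\na\varsigma=0$.

Let $[0,T_1)\subset[0,T_0)$ be the largest interval on which the solution is smooth and
\begin{gather}
 \cN\le M,\qquad|\eta|\le\rho,\qquad a\ge g/2,\label{B1}\\
 \|\na\phi\|_{L^2}+\|\eta\|_{L^2}+\|\omega_s-\delta\varsigma\|_{L^2}+\delta|x_c-x_*|\le\kappa,\label{B2}\\
 \supp\omega_c\subset\overline B(x_c,3\ell),\qquad\supp\omega_s\subset\cA .\label{B3}
\end{gather}
We check below that these conditions hold initially, and we improve each of them. Lemma~\ref{Lcont} then shows that $T_1=T_0$ and that the solution is smooth on $[0,T_0]$.

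\subsubsection{Velocity estimates}
By \eqref{B2}, \eqref{B3}, and Taylor's formula at $x_c$,
\[
 \Bigl|\int\varphi\,\omega_c-\pi\delta\varphi(x_*)\Bigr|\lec\kappa\|\varphi\|_{C^2(B(x_*,4\ell))}.
\]
We apply this in the identity
\[
 u-\bar u=\na^\perp G(\omega_c-\pi\delta\mathrm D)+\na^\perp G(\omega_s-\delta\varsigma)+\na\phi .
\]
Near $x_*$ we also use that $G-\frac1{2\pi}\log|x-y|$ is smooth. With $w=u-\cK*\omega_c$ we obtain, for every $k$,
\begin{equation}\label{vel}
 \|u_r\|_{C^k(\Sigma)}+\|w\|_{C^1(B(x_*,1/10))}+\|u-\bar u\|_{L^2(\cA)}\lec\kappa,\qquad\|u\|_{L^\infty(\cA)}\lec\delta .
\end{equation}
Interpolating between the $L^2$ bounds and $\cN\le M$ gives
\begin{equation}\label{interp}
 \|\eta\|_{H^j}+\|u\|_{H^j(\cC_8)}+\|\na\phi\|_{H^j(\cC_8)}\lec\kappa^{1-j/4},\qquad0\le j\le4 .
\end{equation}
The inequality $\|f\|_{W^{1,\infty}}\lec\|f\|_{L^2}^{1/2}\|f\|_{H^4}^{1/2}$ gives \eqref{small}. Combined with interior estimates for the even extension of $\phi$, it also gives $\|\na\phi\|_{W^{1,\infty}(\Omega)}\lec\kappa^{1/2}$.

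Next, $\|\omega\|_{L^p}\le C_0\delta\ell^{2/p-2}$ for $1\le p\le\infty$. Hence $\|u_r\|_{L^\infty}\le C_0\delta/\ell$, and $\|u_r\|_{W^{1,p}}\le C_0\delta\ell^{2/p-2}$ for each $p\in(1,\infty)$, on the fixed strip $\{|x_2|<5/4\}$. The embedding $W^{1,p}\subset W^{s,3}$ with $p=6/(5-3s)$ yields \eqref{size}.

At $t=0$, conditions \eqref{B2} and \eqref{B3} hold with room to spare by \eqref{par}, and $u_0=u_r$. So \eqref{vel} and the $W^{1,p}$ bound with $p$ close to $1$ give \eqref{data}. In particular $\cN(0)\le C_0$, and the energy is at most $C_0$. Moreover, \eqref{data}, \eqref{mom}, and \eqref{ell} applied to $P_1-g$ in \eqref{P1} show that $a(0)=g+o(1)$. Thus the solution exists locally, and $T_1>0$ if $M>C_0$.

\subsubsection{The core and the shield}
We have $\dot x_c=(\pi\delta)^{-1}\int w\,\omega_c$ and $D_t(\omega_s-\delta\varsigma)=-\delta(u-\bar u)\cdot\na\varsigma$. By \eqref{vel},
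\begin{equation}\label{imp1}
 \|\omega_s-\delta\varsigma\|_{L^2}+\delta|x_c-x_*|\lec T_0\delta\kappa=o(\kappa).
\end{equation}
The particles of the shield move by $O(\delta T_0)=o(1)$. Define $\varpi$ by
\[
 \omega_c(t,x_c+\ell y)=\delta\ell^{-2}\varpi(\delta\ell^{-2}t,y).
\]
It solves the equation in Lemma~\ref{Lell} with $\tilde w=\ell\delta^{-1}(w-\dot x_c)$. Since $\dot x_c$ is an average of $w$ over the core, $|\tilde w|\lec\ell^2\delta^{-1}\kappa=\ell^4$ on $\supp\varpi$. We take $\mu=C\ell^4$ and $\tau_*=L\delta^{-2}$, so that $\mu\tau_*^3\to0$ by \eqref{par}. Lemma~\ref{Lell} confines the core to $B(x_c,2\ell)$, and so \eqref{B3} is improved. The lemma also gives
\[
 \mathsf B(\omega_c)=\delta^2\mathsf B(\varpi)=\frac{i\pi}8\delta^2e^{2i\nu t}+o(\delta^2).
\]

Let $\varphi$ be real and harmonic near $\overline B(x_*,1/5)$, and put $\varphi^\sharp=\frac14(\p_1-i\p_2)^2\varphi(x_*)$. We claim that
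\begin{equation}\label{quad}
 \frac d{dt}\int\varphi\,\omega=\int\omega\,u\cdot\na\varphi=\delta^2\Re\Bigl(\frac{i\pi}8\varphi^\sharp e^{2i\nu t}\Bigr)+o(\delta^2)\|\varphi\|_{C^3}.
\end{equation}
Indeed, $\int\varsigma\,\bar u\cdot\na\varphi=0$, so by \eqref{B2} and \eqref{vel} the shield contributes $O(\delta\kappa)$. The same bound holds for $\int\omega_c\,w\cdot\na\varphi$. What remains is
\[
 \frac12\iint\cK(x-y)\cdot\bigl(\na\varphi(x)-\na\varphi(y)\bigr)\,\omega_c(x)\omega_c(y)\,dx\,dy .
\]
Expand $\varphi$ at $x_*$. The affine part contributes nothing. The quadratic part is $\Re(\varphi^\sharp(x-x_*)^2)$ and contributes $\Re(\varphi^\sharp\mathsf B(\omega_c))$. The remainder has Hessian $O(\ell)$ on $B(x_*,4\ell)$ and contributes $O(\ell\delta^2)$. This proves \eqref{quad}.

Applying \eqref{quad} to the derivatives of $G(x,\cdot)$ with respect to $x\in\Sigma$, we find that
\begin{equation}\label{phirt}
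 \|\p_t\phi_r\|_{C^k(\Sigma)}\lec\delta^2,\qquad\p_t\phi_r=0\ \text{ on }x_2=1 .
\end{equation}

\subsubsection{The surface at low order}
Let $\mathcal X=\frac12\|\na\phi\|_{L^2}^2+\frac g2\|\eta\|_{L^2}^2$. By \eqref{bern} and $\p_t\eta=N\cdot\na\phi+N\cdot u_r$,
\[
 \frac{d\mathcal X}{dt}=\int_\T\Bigl(-\bigl(\p_t\phi_r+\tfrac12|u|^2\bigr)N\cdot\na\phi+\tfrac12|\na\phi|^2\,u\cdot N+g\eta\,N\cdot u_r\Bigr)dx_1 .
\]
By \eqref{interp} with $j=1$, the traces of $u$ and $\na\phi$ are $O(\kappa^{3/4})$ in $L^3(\T)$. By \eqref{phirt}, $|\p_t\phi_r|\lec\delta^2|\eta|$ on $\Gamma_1$. Using \eqref{par}, we get
\[
 \mathcal X\lec\lambda^{-2m}+T_0\bigl(\delta^2\kappa^{7/4}+\kappa^{9/4}+\kappa^2\bigr)=o(\kappa^2).
\]
Together with \eqref{imp1}, this improves \eqref{B2}.

\subsubsection{The Rayleigh-Taylor coefficient}
By \eqref{small}, \eqref{phirt}, and $\cN\le M$, the boundary value of $\p_t\phi$ in \eqref{bern} is $O(\kappa^{1/2})$ in $H^2(\T)$. So \eqref{ell} with $\sigma=5/2$ gives $\|\na\p_t\phi\|_{L^\infty}\lec\kappa^{1/2}=o(\delta^2)$. From \eqref{bern} we then obtain
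\[
 a=g+\bigl(\p_2\p_t\phi_r+\p_2\p_t\phi+u\cdot\p_2u\bigr)\big|_{\Gamma_1}=g+\p_t\p_2\phi_r(x_1,1)+o(\delta^2).
\]
Now $\p_2\phi_r(x_1,1)=\int\varphi_{x_1}\omega$, where, by separation of variables,
\[
 \varphi_{x_1}(y)=\p_{x_1}G\bigl((x_1,1),y\bigr)=\frac1\pi\sum_{k\ge1}\frac{\sinh ky_2}{\cosh k}\sin k(x_1-y_1).
\]
Thus \eqref{quad} gives \eqref{aexp} with $F(x_1)=\frac{i\pi}8\varphi_{x_1}^\sharp$. Since $\Re\varphi^\sharp=\frac12\p_1^2\varphi(x_*)$ for harmonic $\varphi$,
\[
 \Re(iF)=\frac1{16}\sum_{k\ge1}\frac{k^2\sinh(k/2)}{\cosh k}\sin kx_1 .
\]
This function is odd and not identically zero, so it is positive on an interval. Also, \eqref{small} and \eqref{aexp} improve the last two conditions in \eqref{B1}.

\subsubsection{The surface at top order}
We apply Steps~2--4 of Section~\ref{S2} with $b=g$. For small $\ell$, \eqref{size} gives $\cW^3\le C_0\gamma$ and \eqref{interp} gives $\|h\|_{H^3}\le C_0$. So \eqref{energy} becomes $d\cE/dt\le C(M)+C_0\gamma\cE$. Since $\cE(0)\le C_0$ and $C(M)T_0\to0$, we get $\cE\le C_0e^{C_0L}$. The velocity is harmonic in $\cL_{2,9}$ and is $O(\kappa)$ in $L^2$ there, so $\|u\|_{H^m(\cL_{3,8})}\le1$. By \eqref{coer},
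\[
 \cN\le C(C_0e^{C_0L})+1 .
\]
The right side does not depend on $M$. We choose $M$ larger than twice this number. This improves the first condition in \eqref{B1} and completes Step~3.

\subsection{Proof of Step~4}\label{Sres}

We use the system \eqref{good} with $Y=\p_1^m\eta$. Since $\cN\le M$, all the quantities in \eqref{goodb} are $O(1)$, hence $o(\gamma)$. Note also that $\lambda^{1/2}\delta^2=\nu_*g^{-1/2}\gamma$.

\subsubsection{Test fields}
Let $U=u_1|_{\Gamma_1}$, and let $\xi(t,x_1)$ be the Lagrangian label on the surface,
\[
 \p_t\xi+U\p_1\xi=0,\qquad\xi(0,x_1)=x_1 .
\]
The function $U$ is $O(\kappa^{1/2})$ in $C^1$ and $O(1)$ in $C^2$. Hence $\p_1\xi=1+o(\delta^2)$ and $\p_1^2\xi=O(1)$. For a fixed $A\in C^\infty(\T;\mathbb C)$, on which the error terms below may depend, define
\[
 \Phi=\lambda^{-1/2}\chi(z)A(x_1)e^{-i\lambda\xi+\lambda z},\qquad\Xi=i\na^\perp\Phi .
\]
Then $\div\Xi=0$. Differentiating, and using $\p_1\eta=o(\delta^2)$ and $\lambda^{-1}=o(\delta^2)$, we find that $\na\Phi=\lambda\Phi\,(-i,1)+o(\delta^2)$ in $L^2(S)$. Consequently
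\begin{equation}\label{Xi1}
 \|\Xi-\na\Phi\|_{L^2(S)}=o(\delta^2),\qquad\|\Xi\|_{L^2(S)}=\|A\|_{L^2}+o(1).
\end{equation}
On the surface,
\begin{equation}\label{Xi2}
 \Xi\cdot N=i\frac{d}{dx_1}\bigl(\Phi|_{\Gamma_1}\bigr)=\lambda^{1/2}\bigl(A+o(\delta^2)\bigr)e^{-i\lambda\xi}.
\end{equation}
The functions $D_t\xi=(u_1-U)\p_1\xi$ and $D_tz=(u-u|_{\Gamma_1})\cdot N$ are $O(|z|)$ and have bounded gradients. Therefore $|\na D_t\Phi|\lec\lambda^{1/2}(1+\lambda|z|)e^{\lambda z}$. Since $D_t\Xi=i\na^\perp D_t\Phi+O(|\na u||\na\Phi|)$,
\begin{equation}\label{Xi3}
 \|D_t\Xi\|_{L^2(S)}\lec1 .
\end{equation}

\subsubsection{The Mathieu system}
Define the linear functionals
\[
 \mathsf y(A)=\int_\T YAe^{-i\lambda\xi}\,dx_1,\qquad\mathsf p(A)=\int_SV\cdot\Xi\,dx .
\]
The last equation in \eqref{good}, the divergence theorem, and \eqref{Xi1} give
\[
 \frac d{dt}\mathsf y(A)=\lambda^{1/2}\int_\T V\cdot N\,\Phi\,dx_1+O(1)=\lambda^{1/2}\int_S(V\cdot\na\Phi+R_2\Phi)\,dx+O(1)=\lambda^{1/2}\mathsf p(A)+o(\gamma).
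\]
Here we used $\|\Phi\|_{L^2}\lec\lambda^{-1}$. Similarly, the first equation in \eqref{good}, $\div\Xi=0$, and \eqref{Xi3} give $\frac d{dt}\mathsf p(A)=-\int_\T aY\,\Xi\cdot N\,dx_1+O(1)$. By \eqref{Xi2} and \eqref{aexp},
\[
 \frac d{dt}\mathsf p(A)=-\lambda^{1/2}\Bigl(g\,\mathsf y(A)+\frac{\delta^2}2e^{2i\nu t}\mathsf y(FA)+\frac{\delta^2}2e^{-2i\nu t}\mathsf y(\bar FA)\Bigr)+o(\gamma).
\]
Introduce the amplitudes $\mathsf b_\pm=e^{\mp i\nu t}(\sqrt g\,\mathsf y\mp i\mathsf p)$, so that
\begin{equation}\label{yb}
 2\sqrt g\,\mathsf y=e^{i\nu t}\mathsf b_++e^{-i\nu t}\mathsf b_- .
\end{equation}
Since $\nu^2=g\lambda$, the leading terms cancel in their derivatives. In the slow time $t'=\gamma t\in[0,L]$, and with $k_0=\nu_*/(4g)$, we get
\begin{equation}\label{slow}
 \frac d{dt'}\mathsf b_\pm(A)=\pm2i\sqrt g\,k_0\,e^{\mp i\nu t}\bigl(e^{2i\nu t}\mathsf y(FA)+e^{-2i\nu t}\mathsf y(\bar FA)\bigr)+o(1).
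\end{equation}

\subsubsection{Conclusion of the proof of \eqref{growth}}
By \eqref{slow}, the functions $\mathsf b_\pm(A)$ are Lipschitz in $t'$, uniformly in $\ell$. They are bounded by $C\|A\|_{C^1}$, and also by $C\|A\|_{L^2}+o(1)$. The Arzel\`a-Ascoli theorem and a diagonal argument give a subsequence and $B_\pm\in L^\infty(0,L;L^2(\T))$ such that
\[
 \mathsf b_\pm(A)\to\int_\T B_\pm A\,dx_1\quad\text{uniformly on }[0,L],\text{ for every smooth }A .
\]
Insert \eqref{yb} into \eqref{slow} and integrate in $t'$. As $\nu/\gamma\to\infty$, the terms which retain a factor $e^{\pm2i\nu t}$ or $e^{\pm4i\nu t}$ vanish in the limit, by the Riemann-Lebesgue lemma. We are left with
\[
 \p_{t'}B_+=ik_0FB_-,\qquad\p_{t'}B_-=-ik_0\bar FB_+ .
\]
At $t=0$ we have $Y=\varepsilon\cos(\lambda x_1+m\pi/2)$, while $V\to0$ in $L^2(S)$ by \eqref{data}. So $B_\pm(0)=\frac12\varepsilon\sqrt g\,i^m$. Where $F\ne0$, the solution is
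\[
 B_+(t')=\frac{\varepsilon\sqrt g\,i^m}2\Bigl(\cosh(k_0|F|t')+\frac{iF}{|F|}\sinh(k_0|F|t')\Bigr).
\]
On the interval where $\Re(iF)>0$, the real part of the bracket is at least $\cosh(k_0|F|t')$. Therefore $\|B_+(L)\|_{L^2}\ge c_0\varepsilon e^{c_0L}$.

Finally, by \eqref{yb}, $2\sqrt g\,e^{-i\nu t}\mathsf y(A)$ converges weakly-$*$ in $L^\infty(0,L)$ to $\int B_+A$, which is continuous in $t'$. Since $|\mathsf y(A)|\le\|Y\|_{L^2}\|A\|_{L^2}$, it follows that
\[
 \|B_+(L)\|_{L^2}\le2\sqrt g\,\limsup_{\ell\to0}\ \sup_{[0,T_0]}\|Y\|_{L^2}.
\]
This gives \eqref{growth} and completes the proof of Theorem~\ref{T2}.

\section{Proof of Theorem~\ref{T3}: existence}

\step{1} We regularize the data.

Write $u_0=\na^\perp\psi_0$ with $\psi_0=0$ on $\Gamma_0$. Extend $\psi_0$ oddly across $\Gamma_0$, and as an $H^{m+1}$ function across $\Gamma_1(0)$. Mollifying $\psi_0$ and $h_0$ with radial kernels produces smooth data $(u_0^n,h_0^n)$. We have $h^n_0\to h_0$ in $H^m$, and the extended velocities converge in $W^{1,p}$, and in $H^m$ on $\{r<9\rho\}$. In the decomposition of Section~\ref{Spress}, $P_2^n(0)$ converges smoothly near the surface by \eqref{mom}, and $P_1^n(0)$ is bounded in $H^m$. By compactness and the uniqueness of solutions of \eqref{P1}, $a^n(0)\to a(0)$ uniformly. Thus, for large $n$, the data satisfy the assumptions of Theorem~\ref{T1} with the same $K$ and $b$. Let $\varepsilon$ and $M$ be the corresponding constants.

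\step{2} We obtain a common time of existence.

Let $(u^n,h^n)$ be the smooth solutions given by Lemma~\ref{Lcont}. As long as \eqref{ons} and (a) hold, Theorem~\ref{T1} gives $\cN\le M$. The norm $\|\omega^n\|_{L^p}$ is conserved. The interior Calder\'on-Zygmund estimate for the reflected flow, together with the bound in the collar, then gives
\[
 \|u^n\|_{L^\infty}+\|u^n\|_{W^{1/3,3}}\lec\|u^n\|_{W^{1,p}}\le C_*,
\]
with constants independent of $n$. By continuity, \eqref{ons} and (a) cannot fail before a time $T>0$ that is independent of $n$. By Lemma~\ref{Lcont}, the solutions exist on $[0,T]$.

\step{3} We pass to the limit.

The Calder\'on-Zygmund estimate bounds $P_2^n$ in $W^{1,p}$, and $P_1^n$ is bounded in $H^m$. Hence $P^n$ is bounded in $L^\infty_tW^{1,p}_x$ and $\p_tu^n$ in $L^\infty_tL^p_x$. We also have \eqref{press}. Pull the solutions back to $\T\times(0,1)$ by $x_2\mapsto x_2/h^n$. Along a subsequence, $h^n\to h$ in $C_tH^{m-1}$, the velocities converge uniformly, and $\na u^n$, $\p_tu^n$, $P^n$, $\p_th^n$ converge weakly-$*$ in the above spaces. Each term of \eqref{euler} is a product of uniformly convergent factors and at most one weakly convergent factor, so the limit is a solution with the given data. The bounds $\cN\le M$ and $a\ge b/2$ pass to the limit by the weak-$*$ convergence of $h^n$, $u^n$, and $P^n$ in $H^m$ near the surface. This proves Theorem~\ref{T3}.

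\end{document}
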